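# Optimal Hölder bounds for nonlocal competition systems and the fractional Friedland–Hayman inequality

Claude

*Autonomous unpublished manuscript*

**Abstract.** We prove that bounded solutions of strongly competing Gross–Pitaevskii systems with diffusion $(-\Delta)^s$ are bounded in $C^{0,s}$, uniformly in the competition parameter, for every $s\in(0,1)$. The exponent is optimal. No minimality, sign condition or symmetry of the coupling is assumed. This excludes self-segregation, which was open for $s>1/2$. We also prove that the exponent in the fractional Alt–Caffarelli–Friedman formula is exactly $s$. An inequality for random walks reduces the system to a regularised singular Lane–Emden inequality for each component, which we treat by the blow-up scheme of Soave and Terracini.

## 1. Introduction

### 1.1 Previous results

Consider the system
$$(-\Delta)^s u_i=f_i-\beta u_i\sum_{j\ne i}a_{ij}u_j^2,\qquad i=1,\dots,k. \tag{1}$$
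As $\beta\to\infty$ the components segregate. The basic question is which modulus of continuity survives in this limit.

For $s=1$, Noris, Tavares, Terracini and Verzini [NTTV] proved uniform Hölder bounds, and Soave and Zilio [SZ] proved the optimal uniform Lipschitz bound. For $0<s<1$ and constants $a_{ij}=a_{ji}>0$, the best results I know are the following.

* Terracini, Verzini and Zilio proved uniform $C^{0,\alpha}$ bounds for all $\alpha<1/2$ when $s=1/2$ [TVZ1], and for small $\alpha$ in general [TVZ2].
* The best range for uniform bounds, as recorded in [TZ], is $\alpha<\alpha^*$, where
$$\alpha^*=s\ \text{ if } s\le \tfrac12,\qquad \alpha^*=2s-1\ \text{ if } s>\tfrac12 .$$
* Tortone and Zilio [TZ] proved that the limits are $C^{0,\alpha^*}$, and that they are $C^{0,s}$ under a minimality assumption.

So a uniform $C^{0,s}$ bound was not known for any $s<1$, and the known exponent tends to $0$ as $s\downarrow1/2$. Two obstacles were identified in [TVZ2].

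The first is *self-segregation*. For $s>1/2$, the function $|x_1|^{2s-1}$ is $s$-harmonic where it is positive. It was left open in [TVZ2, TZ] whether such a profile, with one component on both sides of an interface, can be a limit of (1).

The second is the lack of a fractional version of the Friedland–Hayman inequality [FH]. For $N\ge2$ let $S^N_+=\{(x,t)\in S^N:t>0\}$. For an open set $\omega\subset S^{N-1}=\partial S^N_+$ put
$$\lambda_1^s(\omega)=\inf\left\{\frac{\int_{S^N_+}t^{1-2s}|\nabla_T\varphi|^2}{\int_{S^N_+}t^{1-2s}\varphi^2}:\ \varphi=0\text{ on }S^{N-1}\setminus\omega\right\},$$
and let $\gamma(\omega)\ge0$ solve $\gamma(\gamma+N-2s)=\lambda_1^s(\omega)$. Define
$$\nu^{\rm ACF}=\inf\left\{\tfrac12\big(\gamma(\omega_1)+\gamma(\omega_2)\big):\ \omega_1\cap\omega_2=\emptyset\right\}.$$
Two hemispheres give the value $s$, and so does the pair $(\emptyset,S^{N-1})$. It was proved in [TVZ2] that $0<\nu^{\rm ACF}\le s$, and the limit $s\to1$ of these exponents was studied in [TTV]. To my knowledge the value of $\nu^{\rm ACF}$ has remained open.

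### 1.2 New results

Fix $N\ge1$, $0<s<1$ and $\Lambda\geq1$. Let
$$Lu(x)=\mathrm{p.v.}\!\int_{\mathbb R^N}(u(x)-u(y))K(y-x)\,dy,$$
where $K$ is even, homogeneous of degree $-N-2s$, and satisfies $\Lambda^{-1}\le K\le\Lambda$ on the unit sphere. This class includes $(-\Delta)^s$. We consider
$$Lu_i=f_i-\beta|u_i|^{p-1}u_i\sum_{j\ne i}a_{ij}(x)|u_j|^q,\qquad i=1,\dots,k, \tag{2}$$
with $\beta>0$, $q>p\ge1$, and measurable coefficients $\Lambda^{-1}\le a_{ij}\le\Lambda$. We do not assume $a_{ij}=a_{ji}$. System (1) is the case $p=1$, $q=2$.

**Theorem 1.** *Let $u_1,\dots,u_k$ solve (2) in $B_2$ in the sense of distributions, with $|u_i|\le M$ in $\mathbb R^N$ and $|f_i|\le M$ in $B_2$. Then*
$$[u_i]_{C^{0,s}(B_{1/2})}\le CM \tag{3}$$
*and*
$$\beta|u_i|^{q+1}|u_j|^p\le CM^2\quad\text{in }B_{3/2},\qquad i\ne j. \tag{4}$$
*The constant $C$ depends only on $L,\Lambda,k,p,q$. The exponent $s$ in (3) cannot be increased, even for (1).*

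By translation and scaling, the same bounds hold on every compact subset of $B_2$.

**Corollary 2 (no self-segregation).** *Take solutions as in Theorem 1, with $M$ fixed and $\beta\to\infty$. Let $u_i$ and $f_i$ denote their weak-$*$ limits along a subsequence. Then $u_i\in C^{0,s}_{\rm loc}(B_2)$, $u_iu_j=0$ in $B_2$ for $i\ne j$, and $Lu_i=f_i$ in $B_2\cap\{u_i\ne0\}$.*

*Suppose $D\subset B_2$ is open and $\mathcal H^{N-s}(D\cap\{u_i=0\})=0$, as happens when this set lies in a hypersurface. Then $Lu_i=f_i$ in all of $D$. If in addition $0\le u_i\not\equiv0$, and $f_i$ is continuous and nonnegative where $u_i=0$, then $u_i>0$ in $D$.*

**Corollary 3.** *Let $L=(-\Delta)^s$ and let $\Omega$ be a bounded $C^{1,1}$ domain. If $u_i\in H^s(\mathbb R^N)\cap L^\infty$ solve (2) in $\Omega$ and vanish outside it, then $\|u_i\|_{C^{0,s}(\mathbb R^N)}\le C\max_j\|f_j\|_{L^\infty(\Omega)}$, with $C$ independent of $\beta$.*

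**Theorem 4 (fractional Friedland–Hayman inequality).** *Let $N\ge2$. For disjoint open sets $\omega_1,\omega_2\subset S^{N-1}$,*
$$\gamma(\omega_1)+\gamma(\omega_2)\ge2s .$$
*Hence $\nu^{\rm ACF}=s$.*

Consequently the two-phase monotonicity formula of [TVZ2, §2.2] holds with the sharp power. Under the hypotheses stated there,
$$r\mapsto r^{-4s}\prod_{i=1}^2\int_{B_r^+}t^{1-2s}\frac{|\nabla v_i|^2}{|(x,t)|^{N-2s}}\,dx\,dt$$
is nondecreasing.

### 1.3 Method

Soave and Terracini [ST] prove a priori bounds for non-minimising solutions of regularised singular Lane–Emden equations, building on [NTTV, DWW]. They blow up at an extremal Hölder quotient, which makes the coefficient of the singular term tend to zero. The limit is then harmonic away from its zero set. They show that the zero set is removable and apply Liouville's theorem.

We bring (2) into this framework. Estimate (4) implies that each component separately satisfies
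$$|Lu_i-f_i|\le A\,\varepsilon^{\sigma}(\varepsilon+|u_i|)^{-1-\sigma},$$
where $\sigma>0$ and $\varepsilon$ is a negative power of $\beta$. The right side scales like the singular nonlinearity $1/|u|$, whose natural exponent is $s$. We run the blow-up at this critical exponent. In [ST] the zero set is removed by a domain variation formula. No such formula is available here, so we use a new Liouville theorem and a sliding barrier.

Estimate (4), the Liouville theorem and Theorem 4 all come from Lemma 5. Its proof adapts the decomposition of a path at its maximum, familiar from proofs of Sparre Andersen's theorem (see [BB, §4.1]).

## 2. Standard facts

Let $\mathcal L=L^1\big(\mathbb R^N,(1+|x|)^{-N-2s}dx\big)$. For $v\in\mathcal L$, $Lv$ is a distribution, and equations and inequalities are understood in this sense. Fix a smooth function $0\le\zeta\le1$ with $\zeta=0$ in $B_{1/2}$ and $\zeta=1$ outside $B_{3/4}$.

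**(F1) Kato's inequality.** *If $v\in\mathcal L$ and $Lv\le g\in L^1_{\rm loc}$ in an open set, then $Lv^+\le g\mathbf 1_{\{v>0\}}$ there. Also $Lv^+\le0$ in any open set where $v^+=0$.*

For the first statement, mollify, use $L\Phi(v)\le\Phi'(v)Lv$ for smooth convex nondecreasing $\Phi$, and let $\Phi(t)\to t^+$. The second is immediate.

It follows that if $0\le U\in\mathcal L$ is continuous and $LU\le0$ in $\{U>0\}$, then $LU\le0$ in $\mathbb R^N$. Indeed $L(U-\delta)^+\le0$ in both $\{U>0\}$ and $\{U<\delta\}$, and we let $\delta\to0$.

**(F2) Evaluation at a minimum.** *Let $v\in\mathcal L$ be continuous in $B_\rho(z)$, with $v\ge v(z)$ there. If $Lv\ge g$ near $z$ with $g$ continuous, then*
$$g(z)\le-\int_{|y-z|>\rho}(v(y)-v(z))K(y-z)\,dy.$$

This is clear for smooth $v$. In general, make the minimum strict by a small smooth perturbation, mollify, evaluate at the nearby minimum point, and pass to the limit.

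**(F3)** *If $v\in L^\infty(\mathbb R^N)$ and $Lv$ is bounded in an open set, then $v$ is locally $C^{0,s}$ there* [RS2, Theorem 1.1]. We always use the continuous representative.

**(F4)** *There is a constant $C_0>0$ such that $L(\rho^2-|x|^2)_+^s=C_0$ in $B_\rho$, for every $\rho>0$.*

For $(-\Delta)^s$ this is Getoor's formula (see [D]). For general $L$, apply the one-dimensional formula on each line through $x$ and integrate over directions.

## 3. Product estimates

**Lemma 5.** *Let $S_n$ be a random walk in $\mathbb R^N$ with i.i.d. steps and $S_0=0$. For disjoint Borel sets $E_1,E_2$, put $\pi_i(n)=\mathbb P(S_1,\dots,S_n\in E_i)$ and $\pi_i(0)=1$. Then*
$$\sum_{j=0}^n\pi_1(n-j)\,\pi_2(j)\le1\qquad\text{for all }n\ge0.$$

*Proof.* For $0\le j\le n$, let $A_j$ be the event
$$S_l-S_j\in E_1\ \text{ for all }j<l\le n,\qquad S_j-S_l\in E_2\ \text{ for all }0\le l<j.$$
The two conditions involve disjoint sets of steps. Reading the first $j$ steps in reverse order, we get $\mathbb P(A_j)=\pi_1(n-j)\pi_2(j)$. If $A_i$ and $A_j$ both occurred with $i<j$, then $S_j-S_i$ would lie in $E_1\cap E_2=\emptyset$. So the events are pairwise disjoint. ∎

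Let $P_t$ be the heat kernel of $L$. It is an even continuous probability density. It is strictly positive, being the convolution of an isotropic stable density with a probability measure. For $\lambda\geq0$ put
$$G_\lambda=(1+\lambda)\int_0^\infty e^{-(1+\lambda)t}P_t\,dt.$$
This is an even probability density, and $G_\lambda*(L+1+\lambda)\varphi=(1+\lambda)\varphi$ for $\varphi\in C_c^\infty$. By scaling,
$$G_\lambda\ge c\,r^{-N}\ \text{ in }B_r,\qquad\text{where } r^{-2s}=1+\lambda. \tag{5}$$

**Lemma 6.** *Let $\mathbb R^N=E_1\sqcup E_2$ be a Borel partition and let $\lambda,M_1,M_2>0$. Let $U_1,U_2\ge0$ be bounded and compactly supported, with*
$$LU_i+U_i+\lambda\mathbf 1_{\mathbb R^N\setminus E_i}U_i\le M_i\quad\text{in }\mathbb R^N.$$
*Put $\theta=\lambda/(1+\lambda)$ and $W_i=(1-\theta)M_i+\theta\,G_\lambda*(\mathbf 1_{E_i}U_i)$. Then $U_i\le W_i$ a.e., and*
$$W_1W_2\le\frac{M_1M_2}{1+\lambda}\quad\text{everywhere.}$$

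*Proof.* The hypothesis says that $(L+1+\lambda)U_i\le M_i+\lambda\mathbf 1_{E_i}U_i$. Mollify, convolve with $G_\lambda$, and remove the mollification. This gives $U_i\le W_i$ a.e. Hence, everywhere,
$$W_i\le(1-\theta)M_i+\theta\,G_\lambda*(\mathbf 1_{E_i}W_i).$$
Since $W_i$ is bounded and $\theta<1$, iteration gives
$$W_i(x)\le(1-\theta)M_i\sum_{n\ge0}\theta^n\pi_i(n),$$
where $\pi_i$ refers to the walk with step density $G_\lambda$ and the set $E_i-x$. Multiply the two series and apply Lemma 5:
$$W_1(x)W_2(x)\le(1-\theta)^2M_1M_2\sum_{n\ge0}\theta^n=(1-\theta)M_1M_2.\qquad∎$$

For $0\le U\in\mathcal L\cap L^\infty_{\rm loc}$ write
$$T(U,R)=\|U\|_{L^\infty(B_{2R})}+R^{2s}\int_{|y|>2R}\frac{U(y)}{|y|^{N+2s}}\,dy.$$

**Lemma 7.** *Let $0\le U_1,U_2\in\mathcal L\cap L^\infty_{\rm loc}$ satisfy $LU_i\le0$ in $\mathbb R^N$ and $U_1U_2=0$ a.e. Then for $0<r\le R/2$,*
$$\prod_{i=1}^2\Big(r^{-N}\int_{B_r}U_i\Big)\le C\Big(\frac rR\Big)^{2s}T(U_1,R)\,T(U_2,R).$$
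*In particular, if neither function is zero, then*
$$T(U_1,R)\,T(U_2,R)\ge cR^{2s}\quad\text{for some }c>0\text{ and all large }R. \tag{6}$$

*Proof.* By scaling assume $R=1$ and $T(U_i,1)=1$. Then $L(U_i\mathbf 1_{B_2})\le C$ in $B_1$. The function $\tilde U_i=(U_i\mathbf 1_{B_2}-\zeta)^+$ equals $U_i$ in $B_{1/2}$ and vanishes outside $B_{3/4}$. By (F1), $L\tilde U_i+\tilde U_i\le C$ in $\mathbb R^N$.

Take $E_1=\{\tilde U_1>0\}$ and let $E_2$ be its complement. Each $\tilde U_i$ vanishes a.e. outside $E_i$, so Lemma 6 applies with any $\lambda$. Choose $1+\lambda=r^{-2s}$. Then $\theta\ge1-2^{-2s}$, and (5) gives $W_i(0)\ge c\,r^{-N}\int_{B_r}U_i$. Since $W_1(0)W_2(0)\le Cr^{2s}$, the claim follows. ∎

## 4. A Liouville theorem at the critical exponent

**Proposition 8.** *Suppose $[w]_{C^{0,s}(\mathbb R^N)}<\infty$ and $Lw=0$ in $\{w\ne0\}$. Then $w$ does not change sign. If $Lw=0$ in all of $\mathbb R^N$, then $w$ is constant.*

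*Proof.* The second statement follows by applying the first to $w-c$ for each constant $c$.

Suppose $w$ changes sign. We may assume $w(0)=0$ and $[w]_{C^{0,s}}\le1$. Put $U_1=w^+$, $U_2=w^-$ and $\langle x\rangle=(1+|x|^2)^{1/2}$. For $\{i,j\}=\{1,2\}$,
$$LU_i(x)=-\int U_j(y)K(y-x)\,dy\quad\text{in }\{U_i>0\}. \tag{7}$$
So $LU_i\le0$ in $\mathbb R^N$, by (F1).

*Step 1: both phases are strict subsolutions.* We have $T(U_i,R)\le CR^s$ for both $i$. Hence (6) gives $T(U_j,R)\ge cR^s$ for both $j$ and all large $R$. For any $A\ge2$,
$$T(U_j,R)\le C\sup_{B_{AR}}U_j+CA^{-s}R^s.$$
Fixing $A$ large, we obtain $\sup_{B_{AR}}U_j\ge cR^s$. By Hölder continuity, $U_j\ge c'R^s$ on a ball of radius $c'R$ inside $B_{2AR}$. Take $R$ to be a fixed large multiple of $\langle x\rangle$. Then (7) gives
$$LU_i\le-c\,\langle x\rangle^{-s}\quad\text{in }\{U_i>0\}. \tag{8}$$

*Step 2: lowering the growth.* Let $\psi=\langle x\rangle^{-\eta}$ with $0<\eta<s$. Then $L(\psi U_i)=\psi LU_i+J$, where
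$$J(x)=\mathrm{p.v.}\!\int(\psi(x)-\psi(y))\,U_i(y)K(y-x)\,dy.$$
This identity holds in distributions, by mollifying $U_i$ and using the bounds below. Fix $x$ and write $\ell=\langle x\rangle$.

In $B_{\ell/2}(x)$ we have $|\nabla\psi|\le C\eta\psi(x)\ell^{-1}$ and $|D^2\psi|\le C\eta\psi(x)\ell^{-2}$. Write $U_i(y)=U_i(x)+(U_i(y)-U_i(x))$ and use that $K$ is even. This ball contributes to $J(x)$ at most
$$C\eta\psi(x)\big(\ell^{s}\ell^{-2}\ell^{2-2s}+\ell^{-1}\ell^{1-s}\big)\le C\eta\psi(x)\ell^{-s}.$$

Outside this ball, $\langle y\rangle\le3|y-x|$. Since $1-t^{-\eta}\le\eta\log t$ for $t>0$, we have there
$$\psi(x)-\psi(y)\le\eta\,\psi(x)\log\frac{3|y-x|}{\ell},\qquad 0\le U_i(y)\le(3|y-x|)^s.$$
So this region also contributes at most $C\eta\psi(x)\ell^{-s}$.

The constants $C$ do not depend on $\eta$. For small $\eta$, (8) therefore gives $L(\psi U_i)\le0$ in $\{U_i>0\}$, and hence in $\mathbb R^N$. But $T(\psi U_i,R)\le CR^{s-\eta}$ for $R\geq1$ and both $i$. This contradicts (6). ∎

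## 5. The regularised singular inequality

For nonnegative solutions of the fractional combustion equation, an estimate of the following type is due to Petrosyan, Shi and Sire [PSS]. We need it for sign-changing solutions of an inequality whose right side decays only polynomially.

**Theorem 9.** *Let $0<\sigma\le1$, $A>0$ and $\varepsilon>0$. Suppose $|u|\le1$ in $\mathbb R^N$, $|f|\le1$, $0\le V\in L^\infty(B_{3/2})$, and*
$$Lu+Vu=f,\qquad V|u|\le A\,\varepsilon^\sigma(\varepsilon+|u|)^{-1-\sigma}\qquad\text{in }B_{3/2}.$$
*Then $[u]_{C^{0,s}(B_{1/2})}\le C(L,\sigma,A)$.*

*Proof.* Put $d(x)=1-|x|$ and
$$Q(u)=\sup_{x\in B_1,\ y\in\mathbb R^N\setminus\{x\}}d(x)^s\,\frac{|u(x)-u(y)|}{|x-y|^s}.$$
This is finite by (F3), and it suffices to bound it. Suppose there are data $(u_n,f_n,V_n,\varepsilon_n)$ with $Q_n=Q(u_n)\to\infty$.

*Step 1: blow-up.* Choose $x_n,y_n$ at which the quotient is at least $Q_n/2$, and put $r_n=|x_n-y_n|$. Since $|u_n|\le1$, we have $R_n:=d(x_n)/(2r_n)\to\infty$. Define
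$$H_n=Q_n\,d(x_n)^{-s}\to\infty,\qquad w_n(x)=\frac{u_n(x_n+r_nx)}{H_nr_n^s},\qquad e_n=\frac{\varepsilon_n}{H_nr_n^s}.$$
Then
$$|w_n(x)-w_n(y)|\le2|x-y|^s\quad(x\in B_{R_n},\ y\in\mathbb R^N),\qquad \operatorname{osc}_{\overline B_1}w_n\ge\tfrac12. \tag{9}$$
In $B_{R_n}$ we have
$$|Lw_n+\tilde V_nw_n|\le\delta_n,\qquad \tilde V_n|w_n|\le\kappa_n\,e_n^\sigma(e_n+|w_n|)^{-1-\sigma}, \tag{10}$$
where each $\tilde V_n\ge0$ is bounded, $\delta_n=r_n^s/H_n\to0$, and $\kappa_n=AH_n^{-2}\to0$. In particular,
$$|Lw_n|\le\delta_n+\frac{\kappa_n}{e_n+|w_n|}. \tag{11}$$

By (9), along a subsequence $w_n-w_n(0)$ converges locally uniformly and in $\mathcal L$. The limit is nonconstant and has finite $C^{0,s}$ seminorm. Suppose that along a further subsequence $|w_n(0)|\to\infty$ or $e_n\ge c>0$. Then (11) makes the limit $L$-harmonic in $\mathbb R^N$, contradicting Proposition 8.

So we may assume that $e_n\to0$ and that $w_n\to w$ locally uniformly and in $\mathcal L$. The limit $w$ is nonconstant, and by (11) it satisfies $Lw=0$ in $\{w\ne0\}$. By Proposition 8, $w$ has one sign and vanishes at some point $x^0$. Replacing $u_n$ by $-u_n$ if necessary, assume $w\ge0$. We will show that $w(x^0)>0$, which is a contradiction.

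Choose $x^1$, $\rho\in(0,1]$ and $c_0>0$ with $w\ge c_0$ in $B_{2\rho}(x^1)$. Choose $R$ so that $B_R$ contains $B_{2\rho}(x^0)$ and $B_{2\rho}(x^1)$. For every $z$, the set $B_{2\rho}(x^1)\setminus B_\rho(z)$ has measure at least $|B_\rho|$. Since $w_n\to w\geq0$ in $\mathcal L$, there is $c_1>0$ such that for large $n$,
$$\int_{|y-z|>\rho}w_n(y)K(y-z)\,dy\ge c_1\qquad\text{for all }z\in B_{2R}. \tag{12}$$

*Step 2: $w_n>0$ in $\overline B_R$ for large $n$.* Put
$$\mu_n=\tfrac1n+\sup_{B_{3R}}w_n^-\to0,\qquad v=w_n+\mu_n\,\zeta\big(\tfrac{\cdot}{2R}\big).$$
Suppose $w_n\le0$ somewhere in $\overline B_R$. Then the minimum of $v$ over $\overline B_{3R}$ is nonpositive, so it is attained at some $z\in\overline B_{3R/2}$. There $w_n(z)\le v(z)\le0$. By (10),
$$Lv\ge-\delta_n-C\mu_n-\|\tilde V_n\|_\infty\,w_n^+ .$$
The last term is continuous and vanishes at $z$. Also $v(y)-v(z)\ge w_n(y)$ for all $y$. So (F2) and (12) give $-\delta_n-C\mu_n\le-c_1$, which is false for large $n$.

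*Step 3: a barrier.* Write $e=e_n$. Let $F(t)=0$ for $0\le t\le e$ and $F(t)=t-e^\sigma t^{1-\sigma}$ for $t>e$. This function is convex. For $t>e$,
$$0<F'(t)\le1,\qquad tF'(t)-F(t)=\sigma e^\sigma t^{1-\sigma},\qquad e+F(t)\ge\sigma t.$$
The last inequality follows from $e^\sigma t^{1-\sigma}\le\sigma e+(1-\sigma)t$.

For $\tau>0$ put $\phi(x)=\tau(\rho^2-|x|^2)_+^s$ and $b=F(\phi)$, so that $0\le b\le\tau$. Let $b(x)>0$ and $t=\phi(x)$. By convexity,
$$b(x)-b(y)\le F'(t)\big(\phi(x)-\phi(y)\big)\quad\text{for all }y.$$
For $|y|\ge\rho$ the two sides differ by exactly $tF'(t)-F(t)$. Hence, by (F4),
$$Lb(x)\le C_0\tau-\sigma e^\sigma t^{1-\sigma}\int_{|y|>\rho}K(y-x)\,dy.$$
The exterior of $B_\rho$ contains a half-space at distance $\rho-|x|$ from $x$. So the last integral is at least $c(\rho-|x|)^{-2s}\ge c\,\tau^2\rho^{2s}t^{-2}$. Using $t\le(e+b(x))/\sigma$, we conclude that
$$Lb\le C_0\tau-c_2\,\tau^2e^\sigma(e+b)^{-1-\sigma}\quad\text{in }\{b>0\}, \tag{13}$$
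where $c_2>0$ is independent of $n$ and $\tau$.

*Step 4: sliding.* Let $C_1=\int_{|h|>\rho}K(h)\,dh$. Fix $\tau<c_0/2$ such that $(C_0+C_1)\tau<c_1/2$. For $\vartheta\in[0,1]$ put
$$x^\vartheta=(1-\vartheta)x^0+\vartheta x^1,\qquad v_\vartheta=w_n-b(\cdot-x^\vartheta).$$
By Step 2 and the choice of $\tau$, we have $v_1>0$ in $\overline B_R$ for large $n$. We claim that $v_\vartheta>0$ in $\overline B_R$ for every $\vartheta$.

If not, take the largest $\vartheta$ for which this fails. Then $v_\vartheta\ge0$ in $\overline B_R$, and $v_\vartheta(z)=0$ at some point $z\in\overline B_R$. By Step 2, $b(z-x^\vartheta)=w_n(z)>0$. Thus $B_\rho(z)\subset B_{2\rho}(x^\vartheta)\subset B_R$, and (13) applies to the translated barrier near $z$. Combining (F2), (10), (12) and (13) gives
$$-\delta_n-C_0\tau+(c_2\tau^2-\kappa_n)\,e^\sigma\big(e+w_n(z)\big)^{-1-\sigma}\le-c_1+C_1\tau.$$
This is impossible once $\kappa_n<c_2\tau^2$ and $\delta_n<c_1/2$. The claim follows.

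Taking $\vartheta=0$, we obtain $w_n(x^0)>F(\tau\rho^{2s})$. Since $e_n\to0$, this gives $w(x^0)\ge\tau\rho^{2s}>0$, the desired contradiction. ∎

## 6. The competition system

### Proof of the estimates in Theorem 1

Divide $u_i$ and $f_i$ by $M$, and replace $\beta$ by $\beta M^{p+q-1}$. We may thus assume $M=1$. The system reads
$$Lu_l+V_lu_l=f_l,\qquad V_l=\beta|u_l|^{p-1}\sum_{m\ne l}a_{lm}|u_m|^q\ge0.$$
Each $u_l$ is continuous in $B_2$, by (F3).

*Proof of (4).* Fix $x_0\in B_{3/2}$ and $i\ne j$ with $u_i(x_0)u_j(x_0)\ne0$. For $l\in\{i,j\}$ put $t_l=|u_l(x_0)|/2$ and
$$U_l(x)=\Big(\operatorname{sgn}(u_l(x_0))\,u_l(x)-t_l-\zeta\big(2(x-x_0)\big)\Big)^+.$$
Then $U_l$ is continuous and compactly supported in $B_2$, and $U_l(x_0)=t_l$. Moreover $|u_l|\geq t_l+U_l$ on $\{U_l>0\}$. By (F1),
$$LU_l+U_l+V_lU_l\le C\quad\text{in }\mathbb R^N.$$

Let $E_i=\{U_i>0\}$ and let $E_j$ be its complement. Outside $E_i$ we have $U_i=0$. At a point outside $E_j$ where $U_j>0$, we have $|u_i|\ge t_i$ and $|u_j|\ge t_j$, and therefore
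$$V_j\ge\lambda:=\Lambda^{-1}\beta\,t_j^{p-1}t_i^q.$$
So Lemma 6 applies, and gives $U_iU_j\le C/\lambda$ a.e. By continuity this holds at $x_0$, where it reads $\beta t_i^{q+1}t_j^p\le C$. This is (4).

*Proof of (3).* Put $\varepsilon=\beta^{-1/(p+q+1)}$ and $\xi_l=|u_l|/\varepsilon$. In $B_{3/2}$ we have
$$\xi_i^{q+1}\xi_j^p\le C\quad\text{for all }i\ne j,\qquad V_i|u_i|\le\Lambda\varepsilon^{-1}\sum_{j\ne i}\xi_i^p\xi_j^q.$$
If $\xi_i\le1$, then $\xi_i^p\xi_j^q\le1+\xi_i^p\xi_j^{q+1}\le C$. If $\xi_i\ge1$, then $\xi_j\le C\xi_i^{-(q+1)/p}$, and so
$$\xi_i^p\xi_j^q\le C\xi_i^{-1-\sigma},\qquad \sigma=\min\Big\{1,\ \frac{q(q+1)-p(p+1)}p\Big\}>0.$$
In both cases
$$V_i|u_i|\le A\,\varepsilon^\sigma(\varepsilon+|u_i|)^{-1-\sigma}, \tag{14}$$
with $A$ independent of $\beta$. Theorem 9 now gives (3). ∎

### Proof of Corollary 2

By (3), the convergence is locally uniform in $B_2$ and $u_i\in C^{0,s}_{\rm loc}(B_2)$. By (4), $u_iu_j=0$. By (14) and its rescalings, the interaction term tends to zero locally uniformly in $\{u_i\ne0\}$. So $Lu_i=f_i$ there.

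Next we use the removability argument of Harvey and Polking. Let $\varphi\in C_c^\infty(D)$. Cover $\operatorname{supp}\varphi\cap\{u_i=0\}$ by the interior of a finite union of nonoverlapping dyadic cubes. Call their centres $z_m$ and their sides $\ell_m$. We can make $\sum\ell_m^{N-s}$ arbitrarily small.

By [HP, Lemma 3.1] there are smooth $\chi_m$, supported in the concentric cubes of side $\frac32\ell_m$, such that $\sum\chi_m=1$ on the union and $|D^\alpha\chi_m|\le C_\alpha\ell_m^{-|\alpha|}$. Then
$$\int L(\chi_m\varphi)=0,\qquad |L(\chi_m\varphi)(y)|\le C\ell_m^N(\ell_m+|y-z_m|)^{-N-2s}.$$
Also $|u_i(y)-u_i(z_m)|\le C|y-z_m|^s$ for a.e. $y\in\mathbb R^N$. Therefore
$$|\langle Lu_i-f_i,\varphi\rangle|\le\sum_m|\langle Lu_i-f_i,\chi_m\varphi\rangle|\le C\sum_m\ell_m^{N-s}.$$
Hence $Lu_i=f_i$ in $D$.

Under the final hypotheses, (F2) at a zero $z\in D$, with $\rho$ small, would give $f_i(z)<0$. So there is no such zero. ∎

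### Proof of Corollary 3

Normalise so that $\max_j\|f_j\|_\infty=1$, and let $d=\operatorname{dist}(\cdot,\mathbb R^N\setminus\Omega)$. The solution of $Lh=1$ in $\Omega$, $h=0$ outside, satisfies $0\le h\le Cd^s$ [RS1, Proposition 1.1]. The weak maximum principle for $L+V_i$ gives $|u_i|\le h$.

Fix $x_0\in\Omega$ and put $r=d(x_0)/2$ and $v_i(x)=r^{-s}u_i(x_0+rx)$. Then $|v_i|\le C(1+|x|)^s$. So the functions $v_i\mathbf 1_{B_3}$ solve a system of the form (2) in $B_2$, with another $\beta$ and uniformly bounded sources. Theorem 1 gives $|u_i(y)-u_i(x_0)|\le C|y-x_0|^s$ for $|y-x_0|<r/2$. For all other $y$, the same bound follows from $|u_i|\le Cd^s$. ∎

### Optimality of the exponent

Let $L=(-\Delta)^s$, $u^*(x)=u(-x_1,x_2,\dots,x_N)$ and $D=B_2\cap\{x_1>0\}$. Let $h$ be as above, with $\Omega=B_2$. Consider the closed convex set
$$\mathcal C=\{u\in L^2:\ 0\le u\le2h,\ \ u\ge u^*\text{ in }D\}.$$
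For $u\in\mathcal C$, let $v$ solve $Lv+\beta(u^*)^2v=x_1^+$ in $B_2$, with $v=0$ outside. Then $0\le v\le2h$. The function $z=v-v^*$ is odd in $x_1$ and satisfies
$$Lz+\beta(u^*)^2z=x_1+\beta\big(u^2-(u^*)^2\big)v^*\ge0\quad\text{in }D.$$
The maximum principle for odd functions, obtained by testing with $z^-\mathbf 1_D$, gives $z\ge0$ in $D$. So $u\mapsto v$ is a continuous compact map of $\mathcal C$ into itself. By Schauder's theorem it has a fixed point $u_\beta$.

The pair $(u_\beta,u_\beta^*)$ is uniformly bounded and solves (1) with sources $x_1^\pm$. In $D$,
$$L(u_\beta-u_\beta^*)=x_1+\beta u_\beta u_\beta^*(u_\beta-u_\beta^*)\ge x_1.$$
The function $L\big(x_1(4-|x|^2)_+^s\big)$ is a positive multiple of $x_1$ in $B_2$ [D]. The same maximum principle therefore gives $u_\beta\ge c\,x_1(4-|x|^2)^s$ in $D$, with $c$ independent of $\beta$.

By Corollary 2, a limit $u\ge0$ of $u_\beta$ is positive in $D$, vanishes in $B_2\setminus D$, and satisfies $Lu\ge0$ in $D$. Let $\mathbf e$ be the first coordinate vector. In the ball $B_{1/2}(\mathbf e/2)$, the function $u$ dominates the Poisson integral of its exterior values. The explicit Poisson kernel gives $u(t\mathbf e)\ge ct^s$ for small $t>0$. Since $u(0)=0$, no uniform $C^{0,\alpha}$ bound holds for $\alpha>s$. This completes the proof of Theorem 1. ∎

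## 7. Proof of Theorem 4

Here $L=(-\Delta)^s$ and $a=1-2s$.

**Claim.** *If $\gamma=\gamma(\omega)<2s$, there is a nonzero, locally bounded, $\gamma$-homogeneous function $U\ge0$ on $\mathbb R^N$ that vanishes a.e. outside the cone over $\omega$ and satisfies $LU\le0$ in $\mathbb R^N$.*

This is the usual correspondence between eigenfunctions and homogeneous solutions. We include a proof because $\omega$ is an arbitrary open set.

Let $\varphi\ge0$ attain $\lambda=\lambda_1^s(\omega)$. It exists by compactness of the weighted Sobolev embedding. Put
$$\mathcal Q(\varphi,\xi)=\int_{S^N_+}t^a(\nabla_T\varphi\cdot\nabla_T\xi-\lambda\varphi\xi).$$
For smooth $\xi\ge0$ and $\delta>0$, the function $\varphi_\delta=(\varphi-\delta\xi)^+$ is admissible, and $(\varphi-\delta\xi)^-\le\delta\xi$. Hence
$$0\le\mathcal Q(\varphi_\delta,\varphi_\delta)\le-2\delta\,\mathcal Q(\varphi,\xi)+O(\delta^2),$$
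and so $\mathcal Q(\varphi,\xi)\le0$.

Write $X=(x,t)$ and let $\Phi(X)=|X|^\gamma\varphi(X/|X|)$. Let $\Xi\ge0$ be smooth and compactly supported in the closed upper half-space. Integrating by parts in the radial variable gives
$$\int t^a\nabla\Phi\cdot\nabla\Xi=\int_0^\infty r^{N-1-2s+\gamma}\,\mathcal Q\big(\varphi,\Xi(r\,\cdot)\big)\,dr\le0. \tag{15}$$
So the even reflection of $\Phi$ is a nonnegative weak subsolution for $\operatorname{div}(|t|^a\nabla\,\cdot\,)$. Such functions are locally bounded [FKS].

Let $U$ be the trace of $\Phi$ on $\{t=0\}$. It lies in $\mathcal L$, since $\gamma<2s$. It is nonzero, because otherwise $\lambda\ge\lambda_1^s(\emptyset)$ and so $\gamma\ge\gamma(\emptyset)=2s$ (see [TVZ2]).

Let $0\le\psi\in C_c^\infty(\mathbb R^N)$, and let $\Psi\ge0$ be its Caffarelli–Silvestre extension [CS]. For compactly supported $\Xi$ of finite weighted energy,
$$\int t^a\nabla\Psi\cdot\nabla\Xi=d_s\int_{\mathbb R^N}\Xi(\cdot,0)\,L\psi,\qquad d_s>0.$$
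The Poisson formula gives $\Psi\le C|X|^{-N}$ and $|\nabla\Psi|\le Ct^{2s-1}|X|^{-N-2s}$ for large $|X|$.

Let $\chi_R$ be a standard cutoff between the balls of radii $R$ and $2R$. By density we may take $\Xi=\chi_R\Psi$ in (15), which gives
$$0\ge d_s\int_{\mathbb R^N}\chi_RU\,L\psi+\int t^a\,\nabla\chi_R\cdot(\Psi\nabla\Phi-\Phi\nabla\Psi).$$
On the annulus $R<|X|<2R$ we have
$$\int t^a\big(|\nabla\Psi|^2+R^{-2}\Psi^2\big)\le CR^{-N-2s},\qquad \int t^a\big(|\nabla\Phi|^2+R^{-2}\Phi^2\big)\le CR^{N-2s+2\gamma}.$$
So the term containing $\nabla\chi_R$ is $O(R^{\gamma-2s})$. Letting $R\to\infty$ gives $\int U\,L\psi\le0$, which proves the claim.

Now suppose $\gamma(\omega_1)+\gamma(\omega_2)<2s$. The claim gives nonzero subsolutions $U_1,U_2$ with $U_1U_2=0$ a.e. By homogeneity,
$$T(U_1,R)\,T(U_2,R)=CR^{\gamma(\omega_1)+\gamma(\omega_2)}.$$
This contradicts (6) as $R\to\infty$. Hence $\nu^{\rm ACF}\ge s$, and two hemispheres give equality. ∎
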